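\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prob}[theo]{Problem}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\QT}{\mathrm{QT}}
\newcommand{\Var}{\operatorname{Var}}

\title[Jiang--Su stability and crossed products]{Jiang--Su stability and crossed products for elementary amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a separable $C^*$-algebra which absorbs the Jiang--Su algebra $\cZ$. We prove that every action of a countable elementary amenable group on $A$ absorbs the trivial action on $\cZ$, up to cocycle conjugacy. In particular, $\cZ$-stability passes to all crossed products by finite groups and by single automorphisms. The algebra need not be simple, nuclear or unital, and there is no hypothesis on the action or on the traces. For simple nuclear algebras, this is the elementary amenable case of a conjecture of Szab\'o. We first treat finite groups, by comparing elements of a fixed-point algebra up to a bounded multiplicity. We then use that case to handle the periodic part of an automorphism.
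\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Jiang--Su stability and group actions}
Let $\cZ$ be the Jiang--Su algebra \cite{JS}. A $C^*$-algebra $A$ is \emph{$\cZ$-stable} if $A\cong A\otimes\cZ$. This is the regularity hypothesis in the classification of simple nuclear $C^*$-algebras, and it has strong consequences without simplicity or nuclearity \cite{Ro}.

An action $\alpha$ of a countable group $G$ on $A$ is \emph{equivariantly $\cZ$-stable} if it is cocycle conjugate to $\alpha\otimes\mathrm{id}_{\cZ}$. In that case $A\rtimes_\alpha G$ is $\cZ$-stable.

\begin{prob}\label{problem}
Let an amenable group $G$ act on a separable $\cZ$-stable $C^*$-algebra $A$. Is $A\rtimes G$ again $\cZ$-stable? Is the action equivariantly $\cZ$-stable?
\end{prob}

Szab\'o conjectured a positive answer when $A$ is simple and nuclear \cite[Conjecture A]{SzSI}. The analogue for McDuff von Neumann algebras is known in full generality \cite{SWvN}.

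\subsection*{Previous work}
There are two kinds of results. The first kind allows any $A$, but requires a strong form of freeness: the Rokhlin property \cite{HW}, or finite Rokhlin dimension with commuting towers \cite{HWZ}.

The second kind requires $A$ to be simple and nuclear. Szab\'o settled the purely infinite case \cite{SzKP}. In the stably finite case, Matui and Sato treated strongly outer actions of elementary amenable groups when there are finitely many extremal traces \cite{MS}. When the extremal traces form a compact space of finite dimension, there are theorems for amenable groups under restrictions on the orbits of traces \cite{Sa,GHV}, and for arbitrary automorphisms \cite{Wo}. Szab\'o and Wouters reduced the conjecture to an equivariant form of uniform property $\Gamma$ \cite{SW}.

The stably finite arguments solve the problem modulo traces, and return to the norm through Matui and Sato's property (SI). That step uses simplicity and nuclearity. The simple nuclear case is under active study, and our account of it may miss very recent work. For general $A$, we know of no earlier answer to either question in Problem \ref{problem}, even when $G$ is $\Z/2\Z$ or $\Z$.

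\subsection*{Our results}
Recall that the elementary amenable groups are those obtained from finite groups and abelian groups by extensions and directed unions \cite{Ch}. They include all virtually solvable groups and all locally finite groups.

\begin{theo}\label{main}
Let $A$ be a separable $\cZ$-stable $C^*$-algebra, and let $G$ be a countable elementary amenable group. Every action $\alpha$ of $G$ on $A$ is cocycle conjugate to $\alpha\otimes\mathrm{id}_{\cZ}$. The same statement holds with the Cuntz algebra $\mathcal O_\infty$ in place of $\cZ$.
\end{theo}

\begin{coro}\label{cor}
Let $A$ be separable and $\cZ$-stable, and let $G$ and $\alpha$ be as above.
\begin{enumerate}[(a)]
\item The crossed product $A\rtimes_\alpha G$ is $\cZ$-stable. If $G$ is finite, so is $A^G$.
\item If $G$ is finite and $A$ is simple, unital and stably finite, then $A\rtimes_\alpha G$ has stable rank one.
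\end{enumerate}
\end{coro}

Blackadar asked whether the crossed product of an AF algebra by a finite group has stable rank one \cite[\S 8.2]{Bl}. Part (b) shows that it does when the AF algebra is simple and unital.

Our method does not reach amenable groups which are not elementary amenable. For those we leave Problem \ref{problem} open.

\subsection*{Fixed-point algebras and multiplicities}
Our comparison step resembles an idea from Afgoustidis and Aubert's study of the $C^*$-algebras of $p$-adic groups \cite[\S 5.4]{AA}, which builds on work of Wassermann, Leung--Plymen and Opdam--Solleveld. They compare two fixed-point algebras $(C(M)\otimes\mathfrak K(V))^G$ and $(C(M)\otimes\mathfrak K(V'))^G$, for a finite group $G$, through the bimodule
\[ X=(C(M)\otimes\mathfrak K(V,V'))^G .\]
Elements of $X$ are produced by averaging. The inner products $t^*t'$ fill up the first algebra as soon as the representations of isotropy groups that occur in $V$ also occur in $V'$. Multiplicities play no role.

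To prove Theorem \ref{main}, we must compare two invariant positive elements $r$ and $b$ inside $F^G$, where $F$ is the central sequence algebra of $A$. We know how to compare them inside $F$. The modules $\overline{rF}$ and $\overline{bF}$ take the place of $V$ and $V'$, and the bimodule becomes $\overline{bF^Gr}$. It may be zero, as it is when $V$ is a sign character and $V'$ is trivial. But the square of a sign character is trivial, and $F$ contains commuting copies of all its separable subalgebras, so we may pass to tensor powers.

We show that the product of $|G|$ commuting copies of $r$ is dominated by a sum of fewer than $2^{|G|}$ inner products $t^*t$, where each $t$ is invariant and has its range under a copy of $b$ (Proposition \ref{benson}). This parallels the fullness statement of \cite{AA}, which does not apply to noncommutative coefficients. Multiplicities again do no harm: the bound depends only on $G$, so we can reserve enough orthogonal copies of $b$ in advance. Part \ref{part1} carries this out.

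\subsection*{On single automorphisms}
Part \ref{part2} treats $G=\Z$; the general case then follows by induction. The comparison step has a direct analogue, with approximate eigenvectors in place of isotypical components. The main difficulty is to find an invariant element of square zero which is full in $F$. We first construct an almost invariant unitary which is almost uniformly distributed for every quasitrace. We use it to glue local solutions, which come from Rokhlin towers away from the periodic locus and from Part \ref{part1} on that locus.

\part{Fixed-point algebras for finite groups}\label{part1}

\section{Central sequences and independent copies}

\subsection{Notation}
We write $a\precsim b$ for Cuntz subequivalence of positive elements, and $[a]$ for the class of $a$ in the Cuntz semigroup $W(B)$ of a unital $C^*$-algebra $B$. An element is \emph{full} if it generates $B$ as a closed ideal. For $a\geq0$, this means that $[1]\le N[a]$ for some $N$. We use three elementary facts.
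\begin{enumerate}[(C1)]
\item If $a\precsim b$ and $\theta>0$, then $(a-\theta)_+=d^*bd$ for some $d$.
\item If $a\le b$ are self-adjoint, then $a_+\precsim b_+$, because $a_+^3\le a_+b_+a_+$.
\item Suppose that $z\ge0$ commutes with a unital subalgebra $D\subset B$. Then an inequality in $W(D)$ remains true in $W(B)$ after all its terms are multiplied by $z$. In particular, a product of full elements of mutually commuting unital subalgebras is full.
\end{enumerate}

An \emph{order zero map} $\phi\colon M_n\to B$ is always completely positive and contractive. Such maps correspond to $*$-homomorphisms $C_0((0,1],M_n)\to B$. They satisfy $\phi(a)\phi(b)=\phi(1)\phi(ab)$ and admit a functional calculus $f(\phi)$; see \cite{WZ}.

\subsection{Replication}
Let $G$ be a countable group. A \emph{$G$-algebra} is a unital $C^*$-algebra $F$ with an action $\alpha$ of $G$. We put $F_\infty=\ell^\infty(F)/c_0(F)$. A $C^*$-subalgebra is \emph{small} if it is separable, invariant, and contains the unit. A \emph{copy} of a small algebra $D$ is a unital equivariant $*$-homomorphism $D\to F$, not necessarily injective. Copies are \emph{independent} if their ranges commute. Consider two conditions.
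\begin{enumerate}
\item[(R)] Every small $D\subset F$ has a copy commuting with any given separable subset of $F$.
\item[(R$^+$)] The same is true for every small $D\subset F_\infty$.
\end{enumerate}
When we take copies of given elements, we choose $D$ large enough that the fullness and Cuntz relations in use already hold in $D$. They then hold in each copy.

For a separable $C^*$-algebra $A$, let $F(A)$ be the quotient of $A_\infty\cap A'$ by the annihilator of $A$. It is unital, and an action on $A$ makes it a $G$-algebra. The next lemma is a standard reindexing argument.

\begin{lemm}\label{reindex}
The $G$-algebra $F(A)$ satisfies \textup{(R$^+$)}.
\end{lemm}

\begin{proof}
Let $D\subset F(A)_\infty$ be small, and let $D_0$ be a countable dense invariant unital $\mathbb Q[i]$-$*$-subalgebra. Represent $b\in D_0$ by a double sequence $(b_{k,n})$ in $A$, bounded by $\|b\|$, which is a central sequence in $n$ for each $k$. Let $a$ run through a countable dense subset of $A$. Enumerate the quantities $\|[b_{k,n},a]\|$ and $\|((bb')_{k,n}-b_{k,n}b'_{k,n})a\|$, together with their analogues for linear combinations, adjoints, the unit and the action. Each satisfies $\lim_k\limsup_n=0$.

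Suppose given countably many central sequences $(c_m)_m$. For each $m$, choose $k_m$ and then $n_m$ so that the first $m$ quantities are less than $1/m$. Require also that $\|[b_{k_m,n_m},c_m]\|<1/m$ for the first $m$ elements $b$ and the first $m$ sequences $c$. Then $b\mapsto(b_{k_m,n_m})_m$ extends to the required copy.
\end{proof}

We use the following criterion of Szab\'o \cite[\S 3]{SzSSA}. For $\mathcal D=\cZ$ or $\mathcal O_\infty$, an action $\alpha$ on a separable $A$ is cocycle conjugate to $\alpha\otimes\mathrm{id}_{\mathcal D}$ if and only if there is a unital $*$-homomorphism $\mathcal D\to F(A)^G$. For trivial $G$, this is the usual criterion for $\mathcal D$-stability. Theorem \ref{main} therefore reduces to a statement about $G$-algebras.

\begin{theo}\label{abstract}
Let $G$ be countable and elementary amenable, and let $F$ be a $G$-algebra satisfying \textup{(R$^+$)}. If $F$ contains $\cZ$ unitally, so does $F^G$. The same holds for $\mathcal O_\infty$.
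\end{theo}

\emph{From now on, $F$ is a $G$-algebra which satisfies \textup{(R)} and contains $\cZ$ unitally.} The inclusion of any small $D$ in $F$ factors through $D\otimes\cZ$. By \cite[Theorem 4.5]{Ro}, it follows that $W(F)$ is almost unperforated:
\begin{equation}\label{unperf}
(k+1)[a]\le k[b]\quad\Longrightarrow\quad[a]\le[b].
\end{equation}

\subsection{Dimension drop algebras}
An \emph{$n$-pair} consists of an order zero map $\phi$ defined on $M_n$ and an element $x$ such that
\[ x^*x=1-\phi(1),\qquad \phi(e_{11})x=x .\]
It is enough to have the second relation together with $x^*x=(1-\phi(1)-\frac12)_+$. Indeed, in that case
\begin{equation}\label{rescale}
(f(\phi),\sqrt2\,x)\ \text{ is an $n$-pair, where } f(t)=\min(2t,1).
\end{equation}

\begin{lemm}\label{criterion}
If $F^G$ contains a $2$-pair, then it contains $\cZ$ unitally.
\end{lemm}

\begin{proof}
A $2$-pair gives a unital $*$-homomorphism from the dimension drop algebra $Z_{2,3}$ \cite[Proposition 5.1]{RW}. Independent copies give one from $Z_{2,3}^{\otimes\infty}$, and that algebra is $\cZ$-stable \cite[Theorem 1.1]{DT}.
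\end{proof}

\section{Invariant order zero maps}

In this section $G$ is any countable group.

\subsection{Joining commuting maps}
The next lemma is a variant of a construction of Winter \cite[\S 2]{Wi}.

\begin{lemm}\label{join}
Let $\phi_1,\dots,\phi_K\colon M_n\to F^G$ be order zero maps with commuting ranges. In the unital $C^*$-algebra they generate, there are an order zero map $\psi$ on $M_n$ and unitaries $u_1,\dots,u_K$ such that $1-\psi(1)=\prod_i(1-\phi_i(1))$ and, for $t\in F$,
\[ \phi_i(e_{11})t=t\quad\Longrightarrow\quad\psi(e_{11})u_it=u_it .\]
\end{lemm}

\begin{proof}
By induction we may take $K=2$. The algebra generated is a quotient of
\[ \{f\in C([0,1]^2,M_n\otimes M_n):\ f(p,0)\in M_n\otimes1,\ f(0,q)\in1\otimes M_n\},\]
with $\phi_1(a)=p\,a\otimes1$ and $\phi_2(a)=q\,1\otimes a$. Let $(w_s)_{s\in[0,1]}$ be a path of unitaries from $1$ to the flip. Define
\[ \psi(a)=(p+q-pq)\,w_{q/(p+q)}(a\otimes1)w_{q/(p+q)}^*,\qquad u_1=w_{pq/(1+q)},\qquad u_2=w_{1-pq/(1+p)}w_1^*,\]
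with $\psi(a)=0$ at the origin. These functions satisfy the boundary conditions, $\psi$ has order zero, and $1-\psi(1)=(1-p)(1-q)$.

The function $\psi(a)u_1-u_1\phi_1(a)$ vanishes where $p=1$. So it is a limit of left multiples of $1-\phi_1(1)$. If $\phi_1(e_{11})t=t$, then $(1-\phi_1(1))t=0$, and hence $\psi(e_{11})u_1t=u_1t$. The edge $q=1$ gives the assertion for $u_2$.
\end{proof}

The following consequence allows us to disregard multiplicities.

\begin{lemm}\label{insert}
In Lemma \ref{join}, suppose that $n$ is even and $n\ge2m$. Let $t_1,\dots,t_m\in F$ satisfy $\phi_{i(\nu)}(e_{11})t_\nu=t_\nu$ for some indices $i(\nu)$. There are an order zero map $\Psi\colon M_2\to F^G$ and a row $(s_1,\dots,s_m)$ over $F^G$, of norm at most one, such that $v=\sum s_\nu t_\nu$ satisfies
\[ 1-\Psi(1)=\prod_i(1-\phi_i(1)),\qquad\Psi(e_{11})v=v,\qquad v^*v=\sum_\nu t_\nu^*t_\nu .\]
\end{lemm}

\begin{proof}
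Let $\Psi$ be the restriction of $\psi$ to a unital copy of $M_2$ whose first diagonal projection is $\sum_{\nu\le n/2}e_{\nu\nu}$. Put $s_\nu=\psi(e_{\nu1})u_{i(\nu)}$. The assertions follow from $\psi(e_{1\mu})\psi(e_{\nu1})=\delta_{\mu\nu}\psi(e_{11})^2$ and $\Psi(e_{11})\psi(e_{\nu1})=\psi(e_{\nu1})\psi(e_{11})$.
\end{proof}

\subsection{Pairs whose first member is invariant}

\begin{prop}\label{half}
Suppose that some $y\in F^G$ has square zero and is full in $F$. For every $n=2^k$, there is an $n$-pair $(\phi,x)$ in $F$ such that $\phi$ takes its values in $F^G$.
\end{prop}

\begin{proof}
We may assume $\|y\|\le1$. Then $y$ is the image of $e_{21}$ under an order zero map $M_2\to F^G$. The product of $k$ independent copies is an order zero map $\phi'\colon M_n\to F^G$ with $\phi'(e_{11})$ full in $F$. For small $\theta>0$, the element $b=(\phi'(e_{11})-\theta)_+$ is still full. Apply the function $\min(t/\theta,1)$ to $\phi'$. We get an order zero map $\phi''$ and an integer $N$ with
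\begin{equation}\label{top}
\phi''(e_{11})b=b,\qquad [1]\le N[b].
\end{equation}
Put $r=1-\phi''(1)$, so that $rb=0$.

Take $K=N^2+1$ independent copies $(\phi_i,b_i,r_i)$, and let $R=r_1\cdots r_K$. The positive elements $z_i=b_i\prod_{l\ne i}r_l$ are mutually orthogonal, and $[R]\le N[z_i]$ by (C3). Therefore
\[ K[R]\le N\sum_i[z_i]\le N[1]\le N^2[b_1].\]
By \eqref{unperf} and (C1), we have $(R-\frac12)_+=x_0^*x_0$ with $x_0\in\overline{b_1F}$. In particular $\phi_1(e_{11})x_0=x_0$. Join the $\phi_i$ by Lemma \ref{join}, and apply \eqref{rescale} to $(\psi,u_1x_0)$.
\end{proof}

\section{The theorem for finite groups}

In this section $G$ is finite, and $E=|G|^{-1}\sum_g\alpha_g$.

\subsection{Isotropy representations and elements of square zero}
The last step of the next proof, which uses orthogonal full elements to merge several elements into one, follows \cite{KR,RT}.

\begin{prop}\label{sqfinite}
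Some $y\in F^G$ has square zero and is full in $F$.
\end{prop}

\begin{proof}
\emph{Step 1: orthogonal full elements.} Let $p,q\in\cZ\subset F$ be nonzero, positive and orthogonal. Choose independent copies $\iota_g$, $g\in G$, of a small algebra containing $\cZ$. Put
\[ P=\prod_g\iota_g(p),\qquad Q=\prod_g\iota_g(\alpha_g(q)).\]
Both are full, by (C3). For $h\in G$ we have $\alpha_h(P)Q=0$, because the factor indexed by $h$ vanishes. So $E(P)$ and $E(Q)$ are orthogonal, invariant and full in $F$. Products of independent copies of these two give arbitrarily many mutually orthogonal positive elements of $F^G$, each full in $F$.

\emph{Step 2: the square-zero elements of $F^G$ generate $F$ as an ideal.} Let $I$ be the closed ideal they generate. It is invariant. Suppose that $B=F/I$ is nonzero. By averaging, $F^G$ maps onto $B^G$. If $a,z\in F^G$, with $a$ self-adjoint, and if $f_1f_2=0$, then $f_1(a)zf_2(a)$ has square zero. So the spectrum of $a$ is a single point in every irreducible representation of $B^G$. Thus $B^G$ is commutative, and so is its weak closure $(B^{**})^G$.

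Take an irreducible representation of $B$ on a Hilbert space $H$. It corresponds to a minimal central projection $c\in B^{**}$ with $cB^{**}=\mathcal B(H)$. The isotropy group $G_c$ acts on $\mathcal B(H)$ through a projective representation $U$. Summing over $G/G_c$ embeds the commutant of $U$ in $(B^{**})^G$. So $U$ is multiplicity free, and $H$ is finite-dimensional. This is impossible, since $B$ contains $\cZ$ unitally.

\emph{Step 3.} Choose square-zero elements $y_1,\dots,y_M\in F^G$ which generate $F$ as an ideal. Choose $h_1,\dots,h_M$ as in Step 1, in a copy commuting with the $y_i$. Then $y=\sum h_iy_i$ is invariant and has square zero. The ideal it generates contains $h_i^2y_i$, and hence $y_i$ by (C3).
\end{proof}

\subsection{Comparison up to a bounded multiplicity}
The identity used below comes from invariant theory. It is Benson's form of the argument of Fogarty for Noether's degree bound; see \cite{Fo,DK}.

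\begin{prop}\label{benson}
Let $x$ be a contraction in a small algebra $D$, and let $b\in D^G$ satisfy $bx=x$. Let $\iota_g$, $g\in G$, be independent copies of $D$, and put $m=2^{|G|}-1$. There are elements $t_S\in F^G$, indexed by the nonempty subsets of $G$, such that
\[ \prod_g\iota_g(x^*x)\le m\sum_St_S^*t_S,\qquad \iota_g(b)t_S=t_S\quad\text{for }g\in S .\]
\end{prop}

\begin{proof}
Write $x_g=\iota_g(x)$, and put $t_S=E\big(\prod_{g\in S}\alpha_g^{-1}(x_g)\big)$. The second assertion holds because $\iota_g(b)$ is invariant and commutes with the other copies.

For each $h\in G$ we have $\prod_g\big(x_g-\alpha_{hg^{-1}}(x_g)\big)=0$, since the factor indexed by $h$ vanishes. The factors lie in commuting subalgebras. Expanding and averaging over $h$ gives
\[ \prod_gx_g=\sum_{S\neq\emptyset}(-1)^{|S|+1}\Big(\prod_{g\notin S}x_g\Big)t_S .\]
Now use the inequality $(\sum a_S)^*(\sum a_S)\le m\sum a_S^*a_S$ for a sum of $m$ terms.
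\end{proof}

\subsection{Conclusion}

\begin{theo}\label{finite}
Let $G$ be finite. If a $G$-algebra $F$ satisfies \textup{(R)} and contains $\cZ$ unitally, then $F^G$ contains $\cZ$ unitally.
\end{theo}

\begin{proof}
Let $n=2^{|G|+1}$. By Propositions \ref{sqfinite} and \ref{half}, there is an $n$-pair $(\phi,x)$ with $\phi$ invariant. Apply Proposition \ref{benson} with $b=\phi(e_{11})$. Then apply Lemma \ref{insert} to the maps $\iota_g\circ\phi$ and the elements $t_S$. We obtain $\Psi\colon M_2\to F^G$ and $v\in F^G$ with
\[ \Psi(e_{11})v=v,\qquad 1-\Psi(1)\le m\,v^*v .\]
By (C1) in $F^G$, there is $d\in F^G$ with $(vd)^*(vd)=(1-\Psi(1)-\frac12)_+$. Now \eqref{rescale} gives a $2$-pair in $F^G$, and Lemma \ref{criterion} applies.
\end{proof}

\part{Single automorphisms and elementary amenable groups}\label{part2}

Until \S\ref{induction}, the group is $\Z$ and $\alpha$ denotes the generating automorphism. We assume that $F$ satisfies (R$^+$) and contains $\cZ$ unitally.

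\section{An almost invariant Haar unitary}

\subsection{Preliminaries on quasitraces}
Since we do not assume exactness, we work with quasitraces. For a unital $C^*$-algebra $B$, let $\QT(B)$ be the compact convex set of normalized $2$-quasitraces, which may be empty. We use the following results of \cite[\S II]{BH}.
\begin{itemize}
\item The set $\QT(B)$ is a Choquet simplex, and its elements extend to all matrix algebras over $B$.
\item The functions $d_\tau(a)=\lim_k\tau(a^{1/k})$, for $\tau\in\QT(B)$, are exactly the lower semicontinuous states of $W(B)$.
\end{itemize}
A quasitrace is linear on commutative subalgebras. So commuting self-adjoint elements have a joint law, and $d_\tau(a)$ is the probability that $a\ne0$. If $z\geq0$ commutes with a unital subalgebra $D$, then $a\mapsto\tau(za)$ is a nonnegative multiple of an element of $\QT(D)$.

Every state of $W(F)$ dominates its lower semicontinuous regularization. Thus \eqref{unperf} and \cite[Proposition 3.2]{Ro} give, for $a\in F_+$:
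\begin{equation}\label{compare}
\text{if $a$ is full and $d_\tau(a)>1/N$ for all $\tau\in\QT(F)$, then $[1]\le N[a]$.}
\end{equation}

\begin{lemm}\label{indep}
Let $D_1,\dots,D_K$ be commuting unital subalgebras of $B$, and let $a_i\in D_i$ be self-adjoint. For $\tau\in\QT(B)$, the joint law of the $a_i$ lies in the closed convex hull of the product measures $\mu_1\otimes\dots\otimes\mu_K$, where $\mu_i$ is the law of $a_i$ under some element of $\QT(D_i)$.
\end{lemm}

\begin{proof}
By induction, it suffices to consider two commuting subalgebras $D,D'$ and to prove the following: on $D_+\times D'_+$, the function $\tau(ab)$ is a pointwise limit of convex combinations of functions $\sigma(a)\sigma'(b)$, with $\sigma\in\QT(D)$ and $\sigma'\in\QT(D')$.

Let $V$ be the real span of the evaluation functions $\mathrm{ev}_a$ on $\QT(D)$, for $a\in D_+$. It contains the constants and separates points, so it is dense in the continuous affine functions. Define $V'$ in the same way.

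For $b\in M_2(D')_+$, the map $a\mapsto\tau((1_2\otimes a)b)$ is a nonnegative multiple of a quasitrace. Suppose that $\sum\lambda_i\mathrm{ev}_{a_i}\ge0$. Then $b\mapsto\sum\lambda_i\tau((1_2\otimes a_i)b)$ is a linear combination of quasitraces which is nonnegative on $M_2(D')_+$. So it defines a $2$-quasitrace on $D'$. It follows that $(\mathrm{ev}_a,\mathrm{ev}_b)\mapsto\tau(ab)$ defines a bilinear form on $V\times V'$, nonnegative on pairs of nonnegative functions and equal to $1$ at $(1,1)$. It extends by continuity. Since $\QT(D)$ is a simplex, a theorem of Namioka and Phelps \cite{NP} says that every such form lies in the closed convex hull of the product forms.
\end{proof}

\subsection{Construction of the unitary}

\begin{prop}\label{haar}
For all large $n$, there are a small algebra $D_n\subset F$ and a unitary $u_n\in D_n$ such that:
\begin{enumerate}[(a)]
\item $\|\alpha(u_n)-u_n\|\le1/n$;
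\item in every irreducible representation of $D_n$, the spectrum of $u_n$ is $1/n$-dense in the circle;
\item for each integer $k\ne0$, we have $\tau(u_n^k)\to0$ as $n\to\infty$, uniformly in $\tau\in\QT(D_n)$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\epsilon=n^{-9}$, $R=n^{10}$, $\lambda=n^{-11}$ and $K=n^{15}$.

\emph{Step 1: a rare event.} The algebra $\cZ$ contains a positive contraction whose law is Lebesgue measure \cite[Theorem 2.1]{Ro}. So it contains a positive contraction $p_0$ which equals $1$ with probability at least $\lambda^{1/(2R+1)}$, is nonzero with probability at most $(2\lambda)^{1/(2R+1)}$, and is orthogonal to some nonzero $q_0\geq0$. Take independent copies $\iota_j$, $|j|\le R$, of a small algebra containing $\cZ$, and let $D$ be the algebra they generate. Put
\[ p=\prod_j\iota_j(p_0),\qquad q=\prod_j\iota_j(\alpha^j(q_0)).\]
Then $q$ is full in $D$, and $q\,\alpha^j(p)=0$ for $|j|\le R$. Each translate of $p$ lies in a unital subalgebra isomorphic to $\cZ^{\otimes(2R+1)}$, which is simple and has a unique quasitrace \cite{Ha}. Under any quasitrace on $D$, it therefore equals $1$ with probability at least $\lambda$, and is nonzero with probability at most $2\lambda$.

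Define
\[ S=\tfrac13\sum_{j\in\Z}2^{-|j|}\alpha^j(p),\qquad T=S^\epsilon .\]
These are positive contractions, and $\frac12S\le\alpha(S)\le2S$. By operator monotonicity,
\begin{equation}\label{mult}
2^{-\epsilon}T\le\alpha(T)\le2^\epsilon T .
\end{equation}
We also have $p/3\le S\le2^{-R}+\sum_{|j|\le R}\alpha^j(p)$. By (C2), every quasitrace on $D$ satisfies
\begin{equation}\label{law}
\Prob(T>\tfrac34)\ge\lambda,\qquad\Prob(T>2^{-n})\le2\lambda(2R+1)\le6/n .
\end{equation}
In every nonzero quotient of $D$, the spectrum of $T$ meets $[\frac34,1]$, because $p$ has norm one there. It also meets $[0,2^{-n}]$, because $qSq\le2^{-R}q^2$.

\emph{Step 2: proof of (a) and (b).} Take $K$ independent copies of $D$, generating an algebra $D_n$, and let $T_1,\dots,T_K$ be the copies of $T$. Put
\[ Y=n^9+T_1+\dots+T_K,\qquad u_n=\exp(in^8\log Y).\]
The element $Y$ also satisfies \eqref{mult}. Since the logarithm is operator monotone, $\|\log\alpha(Y)-\log Y\|\le\epsilon$. This gives (a).

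In an irreducible representation of $D_n$, the $K$ copies generate commuting factors. So the joint spectrum of the $T_i$ is the product of their spectra. Move the coordinates, one at a time, from their minimum to their maximum. We obtain points of the spectrum of $Y$ which go from at most $n^9+1$ to at least $K/2$, in steps of size at most $1$. Along these points $n^8\log Y$ increases by more than $2\pi$, in steps of size at most $1/n$. This gives (b).

\emph{Step 3: proof of (c).} By Lemma \ref{indep}, we may assume that the $T_i$ are independent random variables in $[0,1]$ satisfying \eqref{law}. Let $m\geq n^9$ be the mean of $Y$ and $s^2$ its variance. Then $s^2\le m$.

Put $T_i'=(T_i-2^{-n})_+$, and let $\widetilde T_i$ be an independent variable with the law of $T_i$. Then
\[ \Var T_i=\tfrac12\E(T_i-\widetilde T_i)^2\ge\Prob(T_i\le2^{-n})\,\E(T_i'^2)\ge\tfrac12\E(T_i'^2).\]
The first half of \eqref{law} gives $s^2\ge K\lambda/8=n^4/8$. The second half and the Cauchy--Schwarz inequality give $\sum_i\E T_i'\le(6K/n)^{1/2}(2s^2)^{1/2}\le4n^7s$. Hence
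\[ m\le n^9+1+4n^7s\le8n^7s .\]
So $\kappa=n^8/m$ satisfies $\kappa\le1/n$ and $\kappa s\ge n/8$.

Write $Y=m(1+\Delta)$. Then $n^8\,\E\Delta^2\le n^8/m\le1/n$. Since $|\log(1+\Delta)-\Delta|\le\Delta^2$ for $|\Delta|\le\frac12$, the difference
\[ n^8\log Y-n^8\log m-\kappa(Y-m)\]
tends to zero in probability, uniformly over the laws under consideration. It remains to estimate $\E e^{ik\kappa Y}$. For large $n$ we have $|k|\kappa\le\pi$. The inequality $\cos t\le1-2t^2/\pi^2$ on $[-\pi,\pi]$ then gives
\[ |\E e^{ik\kappa Y}|^2=\prod_i\E\cos\big(k\kappa(T_i-\widetilde T_i)\big)\le\exp(-4\kappa^2s^2/\pi^2),\]
which tends to zero.
\end{proof}

\section{Towers and the periodic quotient}

The aim of this section is the analogue of Proposition \ref{sqfinite}.

\begin{prop}\label{sqZ}
Some $y\in F^\alpha$ has square zero and is full in $F$.
\end{prop}

We shall construct approximate solutions which are full with a constant independent of the error. We treat periodic and aperiodic behaviour separately, as Hirshberg and Wu do for commutative algebras \cite{HWu}. The maximality argument of \S\ref{greedysec} is modelled on Connes's Rokhlin lemma \cite{Co}.

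Fix $w\in\cZ$ with $w^2=0$ and $\|w\|=1$. Fix $N_0$ with $[1]\le N_0[(w^*w-\frac34)_+]$ in $W(\cZ)$, and put $\delta=1/(28N_0)$. These are absolute constants. Given an integer $\ell\geq1$, put
\[ \epsilon=1/\ell,\qquad L=3\ell,\qquad\eta=\epsilon/(100L^2).\]
A contraction $y$ is \emph{good} if $\|y^2\|\le\epsilon$ and $\|\alpha(y)-y\|\le\epsilon$. We write $\widehat y=(y^*y-\frac12)_+$. A positive element is a \emph{marker} if its support projection $s$, taken in the bidual, satisfies
\[ \|s\,\alpha^j(s)\|<\eta\qquad(1\le j\le L).\]
Equivariant $*$-homomorphisms do not increase these norms, so they preserve good elements and markers.

\subsection{The tower over a marker}
Let $s_0,\dots,s_l\in F^{**}$ be projections with $\|s_is_j\|\le\zeta<1/l$ for $i\ne j$. The row $V=(s_0,\dots,s_l)$ satisfies $\|V^*V-\mathrm{diag}(s_i)\|\le l\zeta$. Consequently
\begin{equation}\label{almost}
\|V\|^2\le1+l\zeta,\qquad\Big\|\sum s_i-\bigvee s_i\Big\|\le l\zeta,\qquad\Big[\sum a_i\Big]=\sum[a_i]\ \text{ if } a_i=s_ia_i\in F_+ .
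\end{equation}
For the last assertion, the row $X=(a_i^{1/2})$ satisfies $X^*X\ge(1-l\zeta)\,\mathrm{diag}(a_i)$.

\begin{lemm}\label{tower}
If $c$ is a marker and $\theta>0$, there is a good $y$ with
$\sum_{j=\ell}^{2\ell}[\alpha^j((c-\theta)_+)]\le N_0[\widehat y]$.
\end{lemm}

\begin{proof}
Place $w$ in a unital subalgebra isomorphic to $\cZ$ which commutes with $c$. Let $x=\min(c/\theta,1)\,w$. This contraction has square zero, and lies under the support of $c$. Put $\xi(j)=\min(j/\ell,\,1,\,3-j/\ell)$ and
\[ y=(1+L\eta)^{-1}\sum_{j=0}^L\xi(j)\alpha^j(x).\]
Write the sum as $V\,\mathrm{diag}(\xi(j)\alpha^j(x))\,V^*$, where $V$ is the row of translates of the support of $c$. By \eqref{almost} we have $\|y\|\le1$. The same argument gives $\|\alpha(y)-y\|\le1/\ell$. Only cross terms contribute to $y^2$, so $\|y^2\|\le L^2\eta$. Thus $y$ is good.

Let $a=(c-\theta)_+(w^*w-\frac34)_+$, with support $q$. Then $x^*x\ge\frac34q$. Let $a'=\sum_{j=\ell}^{2\ell}\alpha^j(a)$, with support $q'$. Using \eqref{almost} again,
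\[ y^*y\ge\tfrac34(1+L\eta)^{-2}\sum_{j=\ell}^{2\ell}\alpha^j(q)-L^2\eta\ge\tfrac7{10}q'-\tfrac1{100}.\]
Hence $a'\widehat y\,a'\ge\frac1{10}a'^2$, and $a'\precsim\widehat y$. Finally $[a']=\sum[\alpha^j(a)]$ by \eqref{almost}, and $[(c-\theta)_+]\le N_0[a]$ by (C3).
\end{proof}

\subsection{The periodic quotient}
Markers need not exist, since $\alpha$ may be periodic. Theorem \ref{finite} supplies good elements wherever markers are lacking.

\begin{lemm}\label{dichotomy}
There is a small algebra $D$ containing good elements $y_1,\dots,y_m$, markers $c_1,\dots,c_N$ and a positive element $e$ such that:
\begin{enumerate}[(a)]
\item $[e]\le\sum_i[c_i]$ in $W(D)$;
\item $e+\sum_i\widehat{y_i}$ is full in $D$;
\item $d_\sigma(e)\ge1-2N_0\max_id_\sigma(\widehat{y_i})$ for all $\sigma\in\QT(D)$.
\end{enumerate}
\end{lemm}

\begin{proof}
\emph{Step 1: lifting from the periodic quotient.} Let $k=L!$. For an invariant subalgebra $B$, let $J(B)$ be the closed ideal of $B$ generated by the elements $\alpha^k(x)-x$, $x\in B$. Every separable subset of $F$ lies in a small $B$ with $B\cap J(F)=J(B)$. To see this, take the closure of an increasing union of small algebras with $B_i\cap J(F)\subset J(B_{i+1})$. Every copy of such a $B$ maps $J(B)$ into $J(F)$. So the $\Z/k\Z$-algebra $F/J(F)$ satisfies (R).

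By Theorem \ref{finite}, there is a unital $*$-homomorphism from $\cZ$ to the fixed points of $F/J(F)$; this is trivial if the quotient is zero. Lift the image of $w$ to a contraction $y'\in F$. Then $y'^2$ and $\alpha(y')-y'$ lie in $J(F)$. Averaging translates of a quasicentral approximate unit of $J(F)$ gives one which is also approximately invariant. For a sufficiently late member $h$ of it, the lift $y=(1-h)y'$ is good.

By the choice of $N_0$, we can write
\begin{equation}\label{defa}
1=\sum_{i=1}^{N_0}z_i^*\,\widehat y\,z_i+a,\qquad a=a^*\in J(F).
\end{equation}
In particular $[1]\le N_0[\widehat y]+[(a-\frac12)_+]$. For a finite set $X$ of self-adjoint contractions and $\gamma>0$, consider the closed ideal generated by the elements
\[ t_x=(\alpha^k(x)-x-\gamma)_+,\qquad x\in X .\]
These ideals form a directed family with dense union in $J(F)$. So one of them contains $(a-\frac14)_+$. Fix such $X$ and $\gamma$, and a small algebra $B$ in which all these relations hold.

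\emph{Step 2: markers in tensor powers.} Give the maximal tensor power $B^{\otimes K}$ the diagonal action. We claim that for $x\in X$ and large $K$, the element $t_x^{\otimes K}$ lies in the closed ideal generated by the markers of $B^{\otimes K}$.

Let $x_K$ be the mean of the $K$ copies of $x$. Commutators between its translates have norm at most $2/K$. Let $\Omega=[-1,1]^{\Z}$, with the shift action and coordinates $\omega_j$. Then $\omega_j\mapsto(\alpha^j(x_K))_K$ defines an equivariant $*$-homomorphism
\[ C(\Omega)\to\prod_KB^{\otimes K}\Big/\bigoplus_KB^{\otimes K}.\]
The compact set $\{\omega_k-\omega_0\ge\gamma/2\}$ contains no point of period at most $L$. So there are finitely many continuous functions $f_i\colon\Omega\to[0,1]$, each orthogonal to its first $L$ translates, with $\max_i f_i=1$ on that set. On all of $\Omega$ we have $\omega_k-\omega_0\le\gamma/2+4\sum(f_i-\frac12)_+$.

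Lift $f_i$ to a sequence of positive contractions $f_{i,K}$. For large $K$, we have $\|f_{i,K}\alpha^j(f_{i,K})\|<\eta/4$ for $1\le j\le L$. Hence the elements $(f_{i,K}-\frac12)_+$ are markers. Also for large $K$,
\[ \alpha^k(x_K)-x_K-\gamma\le4\sum_i(f_{i,K}-\tfrac12)_+ .\]
Commutative functional calculus gives $t_x^{\otimes K}\precsim(\alpha^k(x_K)-x_K-\gamma)_+$. The claim now follows from (C2).

\emph{Step 3.} Fix one $K$ which works for all $x\in X$, and put $K'=K|X|$ and $m=2K'$. Take independent copies $\iota_1,\dots,\iota_m$ of $B$. Let $D$ be the algebra they generate, and let $y_i=\iota_i(y)$ and $a_i=\iota_i(a)$. Define
\[ e_\theta=\sum_{|S|=K'}\ \prod_{i\in S}(a_i-\theta)_+,\qquad e=e_{1/2},\]
where $S$ runs through subsets of $\{1,\dots,m\}$.

Each term of $e_{1/4}$ is a limit of sums of products $\prod_{i\in S}\iota_i(b_it_{x_i}b_i')$. In such a product, some $x\in X$ occurs at least $K$ times. By Step 2, $e_{1/4}$ lies in the closed ideal generated by the markers of $D$. Since $e\precsim(e_{1/4}-4^{-K'})_+$, we get (a).

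Modulo the ideal generated by the $\widehat{y_i}$, every $a_i$ equals $1$, by \eqref{defa}. This gives (b).

Under $\sigma\in\QT(D)$, each event $\{a_i\le\frac12\}$ has probability at most $N_0d_\sigma(\widehat{y_i})$. The element $e$ vanishes only where more than half of these events occur. Markov's inequality gives (c).
\end{proof}

\subsection{A maximality argument}\label{greedysec}

\begin{lemm}\label{greedy}
For every $\alpha$-invariant $\tau\in\QT(F)$, there is a good $y$ with $d_\tau(\widehat y)>\delta$.
\end{lemm}

\begin{proof}
Suppose not. Write $d=d_\tau$, and let $\beta$ be the supremum of $d(c)$ over all markers $c$. Lemma \ref{tower} gives $(\ell+1)\beta\le N_0\delta$, and so $(2L+1)\beta\le\frac14$.

Take $D$, $e$ and $c_1,\dots,c_N$ from Lemma \ref{dichotomy}. Choose a marker $c$ and $\theta>0$ such that $c'=(c-\theta)_+$ satisfies $d(c')>\beta-1/(2N)$. Let $\eta'<\eta$ bound all the norms occurring in the definition of the markers $c,c_1,\dots,c_N$. Choose $\zeta>0$ with $\eta'+6\zeta<\eta$, and put
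\[ b=\sum_{|j|\le L}\alpha^j(c),\qquad z=(\theta\zeta^2-b)_+ .\]
Then $d(z)\ge1-d(b)\ge\frac34$.

Let $\iota$ be a copy of $D$ commuting with $z$. The elements $\iota(y_i)$ are good, so Lemma \ref{dichotomy}(c) gives $d(\iota(e))\ge\frac34$. Hence $d(z\,\iota(e))\ge\frac12$. By Lemma \ref{dichotomy}(a) and (C3), one of the elements $c''=z\,\iota(c_i)$ satisfies $d(c'')\ge1/(2N)$.

Let $s'$ and $s''$ be the supports of $c'$ and $c''$. For $|j|\le L$, we have $\alpha^j(s')\le b/\theta$ and $s''bs''\le\theta\zeta^2$. Therefore $\|s''\alpha^j(s')\|\le\zeta$. By \eqref{almost}, the projection $s=s'\vee s''$ is within $\zeta$ of $s'+s''$, and for $1\le j\le L$,
\[ \|s\,\alpha^j(s)\|\le\|s'\alpha^j(s')+s''\alpha^j(s'')\|+5\zeta\le(1+\zeta)\eta'+5\zeta<\eta .\]
So $c'+c''$ is a marker. But $d(c'+c'')=d(c')+d(c'')>\beta$ by \eqref{almost}, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{sqZ}}
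The set of $\tau\in\QT(F)$ such that $d_\tau(\widehat y)\le\delta$ for all good $y$ is compact, convex and invariant. By Lemma \ref{greedy} and the Markov--Kakutani theorem, it is empty. The functions $\tau\mapsto d_\tau(\widehat y)$ are affine and lower semicontinuous. By compactness and Hahn--Banach separation, some finite convex combination of them exceeds $\delta$ on all of $\QT(F)$.

By Lemmas \ref{tower} and \ref{dichotomy}(a,b), there are also finitely many good elements $y$ such that the $\widehat y$ generate $F$ as an ideal. Put the two finite families together, with suitable repetitions. We obtain good elements $y_1,\dots,y_M$ such that
\begin{equation}\label{average}
\sum_i\widehat{y_i}\ \text{ is full},\qquad\frac1M\sum_id_\tau(\widehat{y_i})\ge\frac\delta2\quad\text{for all }\tau\in\QT(F).
\end{equation}

Choose continuous functions $f_i,g_i\colon\mathbb T\to[0,1]$, for $1\le i\le M$, such that the $f_i$ have disjoint supports, $f_ig_i=g_i$, and $g_i$ has mean value greater than $1/(3M)$. Take a copy $(D',u)$ of the pair $(D_n,u_n)$ of Proposition \ref{haar} which commutes with all translates of the $y_i$. If $n$ is large, then:
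\begin{itemize}
\item $\sum_i\|\alpha(f_i(u))-f_i(u)\|\le\epsilon$;
\item each $g_i(u)$ is full in $D'$;
\item $\sigma(g_i(u))\ge1/(3M)$ for all $\sigma\in\QT(D')$.
\end{itemize}

Set $y=\sum_if_i(u)y_i$. This is a contraction, with $\|y^2\|\le\epsilon$ and $\|\alpha(y)-y\|\le2\epsilon$. We have $\widehat y\ge\sum_ig_i(u)\widehat{y_i}$, and the terms of this sum are orthogonal. So $\widehat y$ is full, by (C3) and \eqref{average}. For $\tau\in\QT(F)$ and $k\geq1$, the third property of $u$ gives
\[ d_\tau(g_i(u)\widehat{y_i})\ge\tau\big(g_i(u)\,\widehat{y_i}^{\,1/k}\big)\ge\tfrac1{3M}\,\tau\big(\widehat{y_i}^{\,1/k}\big).\]
Letting $k\to\infty$ and summing, we find $d_\tau(\widehat y)\ge\delta/6$.

Fix an integer $N_1>6/\delta$; it does not depend on $\ell$. By \eqref{compare}, we can write $1=\sum_{i\le N_1}v_i^*\,\widehat y\,v_i$. Put $z_i=h(y^*y)v_i$, where $h(t)=((t-\frac12)_+/t)^{1/2}$. Then
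\[ 1=\sum_{i\le N_1}z_i^*y^*y\,z_i,\qquad\|z_i\|\le\sqrt2 .\]
As $\ell\to\infty$, the elements $y$ and $z_i$ therefore define a full invariant element of square zero in $F_\infty$. Condition (R$^+$) gives a copy of it in $F$.\qed

\section{Proof of the main theorem}

\subsection{Approximate eigenvectors}
We now prove the counterpart of Proposition \ref{benson} for $\Z$. Again the number of terms is bounded independently of $x$.

\begin{prop}\label{gabor}
For every $\epsilon>0$, there are integers $K$ and $m$ with the following property. Let $x$ be a contraction in a small algebra $D$, with $x^*x$ invariant, and let $b\in D^\alpha$ satisfy $bx=x$. Let $\iota_1,\dots,\iota_K$ be independent copies of $D$. Then there is a column $t=(t_1,\dots,t_m)$ over $F$ such that
\[ \sum_\nu t_\nu^*t_\nu=\prod_i\iota_i(x^*x),\qquad\|\alpha(t)-t\|\le\epsilon,\]
and each $t_\nu$ satisfies $\iota_i(b)t_\nu=t_\nu$ for some $i$.
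\end{prop}

\begin{proof}
Let $L$ be large. Put $\xi(j)=\sqrt{2/L}\,\sin(\pi j/L)$ for $0\le j\le L$, and $\xi(j)=0$ otherwise. Then $\|\xi\|_2=1$ and $\|\xi-\xi(\cdot-1)\|_2\le\pi/L$. For an $L$-th root of unity $\zeta$, define
\[ x_\zeta=L^{-1/2}\sum_{j=1}^L\xi(j)\zeta^{-j}\alpha^j(x).\]
We have $bx_\zeta=x_\zeta$. Orthogonality of characters gives $\sum_\zeta x_\zeta^*x_\zeta=x^*x$. It also shows that the column $(\alpha(x_\zeta)-\zeta x_\zeta)_\zeta$ has norm at most $\pi/L$.

By Kato's inequality \cite{Ka}, contractions with $\|a-a'\|\le\theta\le\frac12$ satisfy $\||a|-|a'|\|\le C\theta\log(1/\theta)$, for an absolute constant $C$. So the column $(\alpha(|x_\zeta|)-|x_\zeta|)_\zeta$ has norm $O(L^{-1/2}\log L)$. Let $\omega_L$ be a common bound for the two column norms, depending only on $L$ and tending to zero.

Let $\mathbf z=(\zeta_1,\dots,\zeta_K)$ be a tuple of $L$-th roots of unity. Two of its $K+1$ partial products are within $2\pi/K$ of each other. So we can choose a nonempty set $S(\mathbf z)$ with $|\prod_{i\in S(\mathbf z)}\zeta_i-1|\le2\pi/K$. Put
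\[ t_{\mathbf z}=\prod_{i\in S(\mathbf z)}\iota_i(x_{\zeta_i})\prod_{i\notin S(\mathbf z)}\iota_i(|x_{\zeta_i}|).\]
There are $m=L^K$ of these elements. They satisfy $\sum t_{\mathbf z}^*t_{\mathbf z}=\prod_i\iota_i(x^*x)$, and $\iota_i(b)t_{\mathbf z}=t_{\mathbf z}$ for $i\in S(\mathbf z)$.

Fix $S$. The entries with $S(\mathbf z)=S$ form part of a product of $K$ commuting columns, each of norm at most one. Changing one factor at a time, we see that the column
\[ \Big(\alpha(t_{\mathbf z})-\big(\textstyle\prod_{i\in S}\zeta_i\big)t_{\mathbf z}\Big)_{S(\mathbf z)=S}\]
has norm at most $K\omega_L$. Summing over $S$ gives $\|\alpha(t)-t\|\le2^KK\omega_L+2\pi/K$. Choose first $K$ and then $L$.
\end{proof}

\begin{theo}\label{integers}
If a $\Z$-algebra $F$ satisfies \textup{(R$^+$)} and contains $\cZ$ unitally, then $F^\alpha$ contains $\cZ$ unitally.
\end{theo}

\begin{proof}
Given $\epsilon>0$, take $K$ and $m$ from Proposition \ref{gabor}, and a power of two $n\ge2m$. Propositions \ref{sqZ} and \ref{half} give an $n$-pair $(\phi,x)$ with $\phi$ invariant. Apply Proposition \ref{gabor} with $b=\phi(e_{11})$, and then Lemma \ref{insert}. We get a $2$-pair $(\Psi,v)$ with $\Psi$ invariant. Moreover $\|\alpha(v)-v\|\le\epsilon$, because the row $(s_\nu)$ is an invariant contraction.

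Letting $\epsilon\to0$, we obtain an invariant $2$-pair in $F_\infty$, and hence one in $F$ by (R$^+$). Lemma \ref{criterion} concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{abstract} for $\cZ$}\label{induction}
Let $\mathcal P$ be the class of countable groups for which the assertion about $\cZ$ holds. It contains the finite groups and $\Z$, by Theorems \ref{finite} and \ref{integers}. Note that (R$^+$) for $G$ implies (R$^+$) for each subgroup of $G$.

The class $\mathcal P$ is closed under extensions. Indeed, if $H$ is normal in $G$, then the $G/H$-algebra $F^H$ satisfies (R$^+$), because equivariant maps preserve $H$-fixed points. We apply the assertion first to $H$ and then to $G/H$.

It is also closed under increasing unions $G=\bigcup G_n$. Unital $*$-homomorphisms $\cZ\to F^{G_n}$ combine to give one into $(F_\infty)^G$, and (R$^+$) gives one into $F^G$.

So $\mathcal P$ contains the countable abelian groups, and hence all countable elementary amenable groups.\qed

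\subsection{Proof of Theorem \ref{abstract} for $\mathcal O_\infty$}
The same induction reduces us to finite groups and to $\Z$. If $F$ contains $\mathcal O_\infty$ unitally, then it contains $\cZ$ unitally. So for each $n=2^k$ we have an invariant order zero map $\phi''$ and an element $b$ as in \eqref{top}. Now $(N+1)[1]\le[1]\le N[b]$. By \eqref{unperf}, there is an isometry $x\in F$ with $\phi''(e_{11})x=x$.

Apply Proposition \ref{benson} or Proposition \ref{gabor} to $x$, and then Lemma \ref{insert}, exactly as in Theorems \ref{finite} and \ref{integers}. We obtain an order zero map $\Psi\colon M_2\to F^G$ and $v\in F^G$, with $\Psi(e_{11})v=v$ and $v^*v$ invertible. Then $v'=v(v^*v)^{-1/2}$ and $\Psi(e_{21})v'$ are isometries with orthogonal ranges. Thus $F^G$ is properly infinite, and so contains $\mathcal O_\infty$ unitally.\qed

\subsection{Proof of Theorem \ref{main} and Corollary \ref{cor}}
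Theorem \ref{main} follows from Theorem \ref{abstract} applied to $F(A)$, by Lemma \ref{reindex} and Szab\'o's criterion.

Cocycle conjugate actions have isomorphic crossed products, so $A\rtimes G\cong(A\rtimes G)\otimes\cZ$. For finite $G$, the algebra $A^G$ is a corner of $A\rtimes G$, and $\cZ$-stability passes to hereditary subalgebras \cite{TW}. This proves (a).

In (b), the crossed product is a finite direct sum of simple unital algebras \cite{Ri}. It is finite, since it embeds in $M_{|G|}(A)$. Each summand is $\cZ$-stable by (a), and so has stable rank one by \cite[Theorem 6.7]{Ro}.\qed

\begin{thebibliography}{99}

\bibitem{AA} A. Afgoustidis and A.-M. Aubert, \emph{$C^*$-blocks and crossed products for classical $p$-adic groups}, Int. Math. Res. Not. (2022).

\bibitem{Bl} B. Blackadar, \emph{Symmetries of the CAR algebra}, Ann. of Math. \textbf{131} (1990).

\bibitem{BH} B. Blackadar and D. Handelman, \emph{Dimension functions and traces on $C^*$-algebras}, J. Funct. Anal. \textbf{45} (1982).

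\bibitem{Ch} C. Chou, \emph{Elementary amenable groups}, Illinois J. Math. \textbf{24} (1980).

\bibitem{Co} A. Connes, \emph{Outer conjugacy classes of automorphisms of factors}, Ann. Sci. \'Ecole Norm. Sup. \textbf{8} (1975).

\bibitem{DT} M. Dadarlat and A. Toms, \emph{$\cZ$-stability and infinite tensor powers of $C^*$-algebras}, Adv. Math. \textbf{220} (2009).

\bibitem{DK} H. Derksen and G. Kemper, \emph{Computational invariant theory}, Springer, 2002.

\bibitem{Fo} J. Fogarty, \emph{On Noether's bound for polynomial invariants of a finite group}, Electron. Res. Announc. Amer. Math. Soc. \textbf{7} (2001).

\bibitem{GHV} E. Gardella, I. Hirshberg and A. Vaccaro, \emph{Strongly outer actions of amenable groups on $\cZ$-stable nuclear $C^*$-algebras}, J. Math. Pures Appl. \textbf{162} (2022).

\bibitem{Ha} U. Haagerup, \emph{Quasitraces on exact $C^*$-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{36} (2014).

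\bibitem{HW} I. Hirshberg and W. Winter, \emph{Rokhlin actions and self-absorbing $C^*$-algebras}, Pacific J. Math. \textbf{233} (2007).

\bibitem{HWZ} I. Hirshberg, W. Winter and J. Zacharias, \emph{Rokhlin dimension and $C^*$-dynamics}, Comm. Math. Phys. \textbf{335} (2015).

\bibitem{HWu} I. Hirshberg and J. Wu, \emph{The nuclear dimension of $C^*$-algebras associated to homeomorphisms}, Adv. Math. \textbf{304} (2017).

\bibitem{JS} X. Jiang and H. Su, \emph{On a simple unital projectionless $C^*$-algebra}, Amer. J. Math. \textbf{121} (1999).

\bibitem{Ka} T. Kato, \emph{Continuity of the map $S\to|S|$ for linear operators}, Proc. Japan Acad. \textbf{49} (1973).

\bibitem{KR} E. Kirchberg and M. R\o rdam, \emph{When central sequence $C^*$-algebras have characters}, Internat. J. Math. \textbf{26} (2015).

\bibitem{MS} H. Matui and Y. Sato, \emph{$\cZ$-stability of crossed products by strongly outer actions II}, Amer. J. Math. \textbf{136} (2014).

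\bibitem{NP} I. Namioka and R. R. Phelps, \emph{Tensor products of compact convex sets}, Pacific J. Math. \textbf{31} (1969).

\bibitem{Ri} M. A. Rieffel, \emph{Actions of finite groups on $C^*$-algebras}, Math. Scand. \textbf{47} (1980).

\bibitem{RT} L. Robert and A. Tikuisis, \emph{Nuclear dimension and $\cZ$-stability of non-simple $C^*$-algebras}, Trans. Amer. Math. Soc. \textbf{369} (2017).

\bibitem{Ro} M. R\o rdam, \emph{The stable and the real rank of $\cZ$-absorbing $C^*$-algebras}, Internat. J. Math. \textbf{15} (2004).

\bibitem{RW} M. R\o rdam and W. Winter, \emph{The Jiang--Su algebra revisited}, J. Reine Angew. Math. \textbf{642} (2010).

\bibitem{Sa} Y. Sato, \emph{Actions of amenable groups and crossed products of $\cZ$-absorbing $C^*$-algebras}, Adv. Stud. Pure Math. \textbf{80} (2019).

\bibitem{SzSSA} G. Szab\'o, \emph{Strongly self-absorbing $C^*$-dynamical systems}, Trans. Amer. Math. Soc. \textbf{370} (2018).

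\bibitem{SzKP} G. Szab\'o, \emph{Equivariant Kirchberg--Phillips-type absorption for amenable group actions}, Comm. Math. Phys. \textbf{361} (2018).

\bibitem{SzSI} G. Szab\'o, \emph{Equivariant property (SI) revisited}, Anal. PDE \textbf{14} (2021).

\bibitem{SWvN} G. Szab\'o and L. Wouters, \emph{Dynamical McDuff-type properties for group actions on von Neumann algebras}, J. Inst. Math. Jussieu \textbf{23} (2024).

\bibitem{SW} G. Szab\'o and L. Wouters, \emph{Equivariant property Gamma and the tracial local-to-global principle for $C^*$-dynamics}, Anal. PDE \textbf{18} (2025).

\bibitem{TW} A. Toms and W. Winter, \emph{Strongly self-absorbing $C^*$-algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007).

\bibitem{Wi} W. Winter, \emph{Decomposition rank and $\cZ$-stability}, Invent. Math. \textbf{179} (2010).

\bibitem{WZ} W. Winter and J. Zacharias, \emph{Completely positive maps of order zero}, M\"unster J. Math. \textbf{2} (2009).

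\bibitem{Wo} L. Wouters, \emph{Equivariant $\cZ$-stability for single automorphisms on simple $C^*$-algebras with tractable trace simplices}, Math. Z. \textbf{304} (2023).

\end{thebibliography}
\end{document}
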